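# A derived Z\*-theorem for blocks of finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a block of a finite group $G$ over an algebraically closed field of characteristic $p$, and let $Z$ be a central subgroup of its fusion system. For odd $p$ we prove that $B$ is derived equivalent to its Brauer correspondent in $C_G(Z)$. The defect group is arbitrary, and the classification of finite simple groups is not used. For $p=2$ the same holds if and only if the two blocks have equally many irreducible characters. This condition holds for abelian hyperfocal subgroups, and in general it follows from Alperin's weight conjecture. As an application, Broué's conjecture over the field reduces to blocks whose defect group equals its hyperfocal subgroup. It also implies Rouquier's conjecture whenever the hyperfocal subgroup is central in the defect group.

## 1. Introduction

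Let $k$ be algebraically closed of characteristic $p>0$, and let $B=kGb$ be a block of a finite group $G$. Fix a maximal Brauer pair $(P,e_P)$, with fusion system $\mathcal F$. For $Q\le P$ let $(Q,e_Q)\le(P,e_P)$, and put $B_Q=kC_G(Q)e_Q$. Write $\mathrm k(B)=\dim Z(B)$ for the number of irreducible characters and $\mathrm l(B)$ for the number of simple modules.

If $Z$ is a subgroup of the centre $Z(\mathcal F)$, then $B_Z$ also has defect group $P$ and fusion system $\mathcal F$. The *blockwise Z\*-conjecture* predicts that $B$ and $B_Z$ are Morita equivalent [Sa, §4]. The best previous results known to me are the following.

* For principal blocks the conjecture follows from Glauberman's Z\*-theorem and its odd analogue, which depends on the classification. It is also known for special families, such as nilpotent blocks [Pu1] and blocks with defect group $Q_8$ [KL].
* Külshammer–Okuyama and Watanabe proved $\mathrm k(B)\ge \mathrm k(B_Z)$ and $\mathrm l(B)\ge \mathrm l(B_Z)$, with equality for abelian $P$; see [Sa, Theorem 4.14].
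* Biland [Bi], extending work of Broué, constructed a stable equivalence. He assumes a stronger form of fusion control, and that $P$ is abelian or that $p$ is odd and $Z(P)$ is noncyclic.
* The preprint [OA] announces a proof of the blockwise Alperin weight conjecture. This gives the numerical equalities, but no equivalence of categories.

Let $D\le P$ be the hyperfocal subgroup, generated by the groups $[Q,O^p(\mathrm{Aut}_{\mathcal F}(Q))]$ for $Q\le P$.

**Theorem A.** *Let $Z\le Z(\mathcal F)$. Then $B$ and $B_Z$ are derived equivalent if and only if $\mathrm k(B)=\mathrm k(B_Z)$. This equality, and hence the derived equivalence, holds in each of the following cases:*

*(a) $p$ is odd;*

*(b) $D$ is abelian;*

*(c) the blocks $B_Q$, for $Q\le P$, satisfy Alperin's weight conjecture.*

Granting [OA], the derived equivalence therefore exists for every block at every prime. Nothing else here depends on [OA]. Derived equivalent local algebras are Morita equivalent [RZ], so when $\mathrm l(B)=1$ we obtain the conjectured Morita equivalence over $k$.

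Rouquier conjectured that, if $D$ is abelian, then $B$ is derived equivalent to its Brauer correspondent in $N_G(D)$; see [Ro, A.2] and [Sa, Conjecture 4.15]. Hu, Zhang and Zhou showed that for $D$ cyclic or Klein four, Puig's hyperfocal subalgebra is derived equivalent to a block with defect group $D$. They proved Broué's conjecture for these $D$ when $P$ is abelian; see [HZZ] and their earlier work recalled there. Theorem A gives the following general statement.

**Theorem B.** *Let $p$ be any prime and suppose $D\le Z(P)$. There is a block $\bar B$ of a section of $G$, with defect group $D$, such that:*

1. *the hyperfocal subalgebra of $B$ is derived equivalent to $\bar B$;*
2. *$B$ is derived equivalent to $\bar B\otimes k[P/D]$;*
3. *if $\bar B$ satisfies Broué's abelian defect group conjecture, then $B$ is derived equivalent to its Brauer correspondents in $N_G(D)$ and in $N_G(P)$.*

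Thus it suffices to prove Broué's conjecture over $k$ when $P=D$. Moreover, Rouquier's conjecture holds over $k$, with $P/D$ arbitrary, when $D$ is central in $P$ and is cyclic, Klein four, or a $2$-group of rank four. Broué's conjecture is known for these defect groups [Li, Chapters 11–12], [EL].

All our equivalences are over $k$. We do not prove that they are splendid, that they lift to the blocks over a valuation ring, or that they are Morita equivalences in general.

**Method.** For $u\in Z(\mathcal F)$ we find a central unit $z\in B$ that imitates $u$, and use $u-z$ as a differential on a projective $B$-module. By Smith theory, the stable endomorphism algebra of the resulting object is $B_{\langle u\rangle}$. Rigidity turns this object into a bounded complex. A transfer computation and the vanishing of integral $HH^1$ then show that the complex is tilting.

Central units of order $p$ appear in Robinson's work on the odd Z\*-theorem [Rb], and the categorical view of Smith theory is Treumann's [Tr]. Lemma 3.1 is a variant of the principle that rigid objects are gradable. The truncation in Lemma 3.2 is modelled on Orlov's treatment of graded singularity categories.

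We use standard block theory and fusion theory from [Th, Li, AKO], and Rickard's Morita theory [Ri1]. Modules are right modules unless stated otherwise.

## 2. The Brauer correspondent of a central subgroup

Fix $Z\le Z(\mathcal F)$, and put $H=C_G(Z)$, $e=e_Z$ and $C=B_Z$. There is an algebra homomorphism
$$\beta:Z(B)\to Z(C),\qquad y\mapsto \mathrm{Br}_Z(y)e .$$
In a primitive decomposition of $be$ in $(kG)^H$, exactly one idempotent $f$ satisfies $\mathrm{Br}_Z(f)=e$. Fix this $f$.

**Lemma 2.1.** *(a) If ${}^gZ\le H$ and $\mathrm{Br}_{{}^gZ}(f)\,{}^ge\ne0$, then $g\in H$.*

*(b) We have $\beta(\mathrm{Tr}_H^G(fy))=y$ for $y\in Z(C)$. Hence $\beta$ is surjective and $\mathrm{Tr}_H^G(f)$ is a unit of $Z(B)$.*

*Proof.* (a) Since $\mathrm{Br}_P(f)e_P\neq0$, the pointed group of $H$ defined by $f$ contains the local pointed group $P_\gamma$ associated with $e_P$. As $P$ is a defect group of $b$, this is a maximal local pointed subgroup. Every local pointed subgroup is therefore $H$-conjugate into $P_\gamma$ [Th, §18]. Inclusion of local pointed groups implies inclusion of Brauer pairs [Th, §40]. Thus ${}^{hg}(Z,e)\le(P,e_P)$ for some $h\in H$. Every $\mathcal F$-morphism $Z\to P$ is the inclusion, so $hg\in H$.

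(b) By Mackey's formula, $\beta(\mathrm{Tr}_H^G(fy))$ is the sum of $\mathrm{Br}_Z({}^x(fy))e$ over the cosets $xH$ with $Z\le{}^xH$. By (a) with $g=x^{-1}$, only the coset $H$ contributes, and it gives $y$. The last assertion holds because $Z(B)$ is local. ∎

Now suppose that $Z=\langle u\rangle\neq1$ and $u^p\in Z(G)$. Put $A=fBf$, and let a group $R=\langle r\rangle$ of order $p$ act on $A$ through conjugation by $u$. The algebra map $C\to A$, $c\mapsto cf$, is split by the $kH$-bimodule map $A\to C$ that discards the coefficients outside $H$. On the fixed points $A^u$, this last map is $\mathrm{Br}_Z$. If $Y$ is its kernel, then
$$A=C\oplus Y\qquad\text{as $C$-bimodules.}$$

**Lemma 2.2.** *The $k[R\times H]$-module $Y$ is projective, whether $H$ acts on the right or on the left.*

*Proof.* By symmetry we treat the right action. Let $Z\times H$ act on $kG$ by $(x,h)y=xyh^{-1}$. The element $(u^p,u^p)$ acts trivially. The quotient by the subgroup it generates is $R\times H$, with $r=(u,u)$. The module $Y$ is a summand of this permutation module.

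The nontrivial point stabilisers in $R\times H$ have order $p$. They are the images of the groups $\Delta_g=\{(x,x^g):x\in Z\}$ with $Z^g\le H$. The Brauer quotient of $A$ at $\Delta_g$ is
$$e\,kHg\,\mathrm{Br}_{Z^g}(f)=kHg\;e^g\,\mathrm{Br}_{Z^g}(f).$$
If $g\notin H$, this is zero by Lemma 2.1(a). If $g\in H$, it is $C$, which is accounted for by the summand $C$ of $A$. So the $p$-permutation module $Y$ has zero Brauer quotient at every nontrivial $p$-subgroup, and is projective. ∎

The main work is the following theorem.

**Theorem 2.3.** *In this situation, suppose that $z\in Z(B)$ satisfies $\beta(z)=ue$ and $z^p=u^pb$. Then $B$ has a tilting complex with endomorphism algebra $C$, and $\beta$ is bijective.*

## 3. Algebraic preliminaries

**Lemma 3.1.** *Let $M$ be a finite-dimensional module over a $k$-algebra, with endomorphism algebra $A$. Let $d,h\in A$ satisfy $d^p=0$ and $[h,d]=d$, and put $\delta=[d,-]$. Assume that for $x\in A$,*
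$$\delta^{p-1}(x)=0\ \text{ and }\ [h,x]-x\in\delta A\quad\Longrightarrow\quad x\in\delta A. \tag{$*$}$$
*Then there is a module decomposition $M=\bigoplus_{j\in\mathbb Z}M_j$ with $dM_j\subseteq M_{j+1}$.*

*Proof.* Consider the affine scheme
$$\mathcal V=\{(d',h')\in A\times A: d'^p=0,\ [h',d']=d'\}.$$
In characteristic $p$ we have $\sum_i d^ixd^{p-1-i}=\delta^{p-1}(x)$. A tangent vector $(x,y)$ at $(d,h)$ therefore satisfies $\delta^{p-1}(x)=0$ and $[h,x]-x=\delta(y)$. By $(*)$, the tangent space has dimension at most $\dim\delta A+\dim\ker\delta=\dim A$.

The map $A^\times\times\ker\delta\to\mathcal V$, $(g,c)\mapsto(gdg^{-1},g(h+c)g^{-1})$, has fibres of dimension at most $\dim\ker\delta$. The closure $\mathcal V_0$ of its image is irreducible, contains $(d,h)$, and has dimension at least $\dim A$. Hence $(d,h)$ is a smooth point, and $\mathcal V_0$ is the only component through it.

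The line $\{(td,h):t\in k\}$ lies in $\mathcal V$, and so in $\mathcal V_0$. Thus every $td$ lies in the closure of the conjugacy class of $d$. An orbit is open in its closure, so $td$ is conjugate to $d$ for all but finitely many $t$.

Choose such a $t\in k^\times$ of order greater than $\dim M$, and write $gdg^{-1}=td$. Then $d$ maps the generalised $\mu$-eigenspace of $g$ into the generalised $t\mu$-eigenspace. The eigenvalues contain no complete $\langle t\rangle$-orbit. We can therefore label them by integers so that multiplication by $t$ adds one. This gives the decomposition. ∎

Next let $B$ be any finite-dimensional self-injective $k$-algebra. Put $\Sigma=k[d]/(d^p)$ and $\Lambda=B\otimes\Sigma$. Grade $\Lambda$ by giving $B$ *weight* $0$ and $d$ weight $1$. The stable category of finite-dimensional $\Lambda$-modules is the bounded derived category modulo perfect complexes [Ri2], and likewise for graded modules.

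For $X\in K^b(\mathrm{proj}\,B)$, let $X^\natural$ be the stable object obtained by placing $X$ in weight $0$ and letting $d$ act as zero. The external tensor product gives an isomorphism
$$\bigoplus_{n\in\mathbb Z}\mathrm{Hom}(X,X'[n])\otimes\widehat{\mathrm{Ext}}^{-n}_\Sigma(k,k)\ \cong\ \underline{\mathrm{Hom}}_\Lambda(X^\natural,X'^\natural), \tag{1}$$
compatible with composition and weights. Indeed, the map is bijective when $X$ and $X'$ are shifts of $B$, and the general case follows by taking cones and summands.

The minimal complete resolution $\mathbf t$ of $k$ over $\Sigma$ has differentials alternately $d$ and $d^{p-1}$. It shows that $\widehat{\mathrm{Ext}}^{-n}_\Sigma(k,k)$ is one-dimensional, of weight
$$w(n)=\begin{cases}np/2,&n\text{ even},\\ (n+1)p/2-1,&n\text{ odd}.\end{cases}$$
The even part of this Tate algebra is a Laurent polynomial ring. Since $w(n)=0$ only for $n=0$, the functor $X\mapsto X^\natural$ into the *graded* stable category is fully faithful. Also, $X[n]^\natural$ is a weight shift of $X^\natural$ if $n$ is even or $p=2$.

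**Lemma 3.2.** *Let $M$ be a finite-dimensional graded $\Lambda$-module that is projective over $B$. Suppose that $d:M\to M$ factors through a projective $\Lambda$-module. After shifting the weights of the indecomposable graded summands of $M$, we have $M\cong T^\natural$ in the graded stable category for some $T\in K^b(\mathrm{proj}\,B)$.*

*Proof.* We may assume that $M$ is indecomposable as a graded module and is not projective.

Let $N$ be a bounded complex of $B$-projective graded $\Lambda$-modules with weights in $[j,s]$, where $s-j\ge p-1$. The cone of $N_j\otimes\Sigma\to N$ is stably isomorphic to $N$. It has weights in $[j,s]$ and is acyclic in weight $j$, so it is quasi-isomorphic to its subcomplex of weights greater than $j$. By repetition, $M$ is stably isomorphic to such a complex $N$ with weights in $[s-p+2,s]$.

Multiplication by $d$ is stably zero on $N$. Hence $N$ is stably a summand of its cone $L$, which has weights in $[s-p+2,s+1]$.

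Let $x$ be a new variable of weight one. Form the Koszul complex of the commuting operators $x$ and $x-d$ on $N\otimes k[x]$, regarded as a complex of graded $B[x]$-modules. Both operators are injective with cokernel $N$. Dividing by $x-d$ gives a quasi-isomorphism onto $L$, with $x$ acting as $d$. Dividing by $x$ gives a quasi-isomorphism onto the cone $L'$ of $-d$, with $x$ acting as zero.

Now factor out all weights greater than $s+1$. This exact operation leaves $L$ and $L'$ unchanged, and makes $x^p$ act as zero on the Koszul complex. Thus $L\cong L'$ in the graded derived category of $\Lambda$.

The complex $L'$ is the direct sum of its weight components. It is therefore a sum of weight shifts of objects $X^\natural$ with $X$ indecomposable. These objects are indecomposable by full faithfulness. By Krull–Schmidt, $M$ is one of them. ∎

**Lemma 3.3.** *Let $\Gamma$ be a finite-dimensional $\mathbb Z$-graded $k$-algebra whose degrees are all divisible by $m\neq0$. Let $1=\sum\epsilon_i$ be a primitive decomposition in $\Gamma^0$. Suppose that the derivation multiplying $\Gamma^n$ by $n/m$ is inner. Then there are $\alpha_i\in k$ with $n/m=\alpha_j-\alpha_i$ in $k$ whenever $\epsilon_j\Gamma^n\epsilon_i\ne0$.*

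*Proof.* The derivation is $[c,-]$ for some $c\in\Gamma^0$, and $c$ commutes with each $\epsilon_i$. As $\epsilon_i\Gamma^0\epsilon_i$ is local, $(c-\alpha_i)\epsilon_i$ is nilpotent for some $\alpha_i\in k$. The only eigenvalue of $[c,-]$ on $\epsilon_j\Gamma\epsilon_i$ is then $\alpha_j-\alpha_i$. ∎

Let $W$ be the ring of Witt vectors of $k$.

**Lemma 3.4.** *Let $\mathcal O$ be $k$ or $W$, and let $B'$ be an $\mathcal O$-algebra that is free of finite rank. Let $T'$ be a perfect complex generating $D(B')$. Suppose that $\Gamma'=\bigoplus_n\mathrm{Hom}(T',T'[n])$ is $\mathcal O$-free and lies in even degrees, and that $HH^*(\Gamma')$ lies in internal degree zero. Then $HH^n(B')\cong HH^n(\Gamma')$ for all $n$.*

*Proof.* Let $\mathcal E$ be the dg endomorphism algebra of $T'$. By derived Morita invariance [Ke2], $HH^*(B')\cong HH^*(\mathcal E)$. Filter the Hochschild complex of $\mathcal E$ by the number of arguments. This filtration is complete and exhaustive, and its $E_2$-page is $HH^*(\Gamma')$ with its internal grading. The page has a single nonzero row. The spectral sequence therefore degenerates, and it converges by [We, 5.5.10]. ∎

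## 4. Proof of Theorem 2.3

### Step 1. Construction of the complex

Put $M=fB$, so that $\mathrm{End}_B(M)=A$, and put
$$d=(u-z)f\in A,\qquad \delta=[d,-]=[u,-].$$
Then $d^p=0$, so $M$ is a module over $\Lambda=B\otimes\Sigma$.

The element $z$ is a unit. We may therefore also identify $\Lambda$ with $B\otimes kR$ by setting $r=1+z^{-1}d$. Then $r$ acts on $M$ as $a=uz^{-1}f$, and on $A$ as conjugation by $u$. For $\Lambda$-modules $L,L'$ with $L$ projective over $B$, we have
$$\underline{\mathrm{Hom}}_\Lambda(L,L'[n])=\hat H^n(R,\mathrm{Hom}_B(L,L')). \tag{2}$$

Since $\delta(y)=(uyu^{-1}-y)u$, Lemma 2.2 says that $Y$ is a projective right $C[\delta]/(\delta^p)$-module. Also $\delta C=0$. Hence the Brauer map induces
$$\underline{\mathrm{End}}_\Lambda(M)=A^u/\delta^{p-1}A\cong C. \tag{3}$$
Under this isomorphism, $Z(B)$ acts through $\beta$.

We have $\mathrm{Br}_Z(d)=ue-\beta(z)=0$, so $d\in\delta^{p-1}Y$. Thus $d$ is stably zero, and there is an element
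$$h\in Y\quad\text{with}\quad [h,d]=d.$$

We check condition $(*)$. If $\delta^{p-1}(x)=0$, then $x=c+\delta(y)$ with $c\in C$. We have $[h,c]\in Y$, because $h\in Y$. We also have $[h,\delta y]=\delta y+\delta[h,y]\in Y$. So $[h,x]-x\in -c+Y$. If this element lies in $\delta A\subseteq Y$, then $c=0$, as required.

Lemmas 3.1 and 3.2 now give a grading on $M$ and a complex $T\in K^b(\mathrm{proj}\,B)$ with $M\cong T^\natural$ in the graded stable category. By (3), the algebra $C$ acquires a weight grading.

### Step 2. The graded endomorphism algebra of $T$ is $C$

Let $h'\in A$ act as the scalar $j$ on $M_j$. Then $[h',d]=d$, so $h'-h\in A^u$. Since $[h,C]\subseteq Y$, the derivation of $C$ that multiplies by the weight is
$$c\longmapsto\mathrm{Br}_Z[h',c]=[\mathrm{Br}_Z(h'-h),c].$$
It is therefore inner.

Write $T=\bigoplus T_i$ with each $T_i$ indecomposable. By (1) and Lemma 3.3, there are $\alpha_i\in k$ such that
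$$\mathrm{Hom}(T_i,T_j[n])\neq0\quad\Longrightarrow\quad w(n)=\alpha_j-\alpha_i\text{ in }k. \tag{4}$$
As $B$ is symmetric, $\mathrm{Hom}(T_i,T_j[n])$ is dual to $\mathrm{Hom}(T_j,T_i[-n])$. If these spaces are nonzero for an odd $n$, then $\alpha_j-\alpha_i=-1=\alpha_i-\alpha_j$. So for odd $p$, only even $n$ occur.

We may shift each $T_i$ by an even integer, or by any integer if $p=2$, since this only changes the grading of $M$. Because $C$ is indecomposable, the graph joining $i$ and $j$ when $\mathrm{Hom}(T_i,T_j[n])\ne0$ for some $n$ is connected. By shifting along a spanning tree, we arrange that
$$\text{the graph joining $i$ and $j$ when }\mathrm{Hom}(T_i,T_j)\ne0\text{ is connected.} \tag{5}$$
Apply (4) to this new grading. All the $\alpha_i$ are now equal, so only even $n$ occur for $p=2$ as well.

By (1) and (3), we obtain an algebra isomorphism
$$\Gamma:=\bigoplus_n\mathrm{Hom}(T,T[n])\ \cong\ C,$$
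where $\Gamma$ lies in even degrees and degree $n$ corresponds to weight $np/2$. It remains to prove that $T$ generates and that $\Gamma=\Gamma^0$.

### Step 3. The complex $T$ generates $D(B)$

We use support varieties [Be, Chapter 5]. Write $\mathrm{thick}(L)$ for the thick subcategory generated by $L$ in the relevant stable category.

Make $N=Bf$ a $k[H\times R]$-module, with $r$ acting as right multiplication by $a^{-1}$. It is projective over $H$. Its variety, inside $V_{H\times R}=V_H\times\mathbb A^1$, therefore meets the hypersurface $V_H\times0$ only at the origin. So this variety has dimension at most one, and its components meet only at the origin.

Put $\ell=0\times\mathbb A^1$. Carlson's decomposition theorem [Be, 5.12.1] gives
$$N=N'\oplus N'',\qquad V(N')\subseteq\ell,\qquad V(N'')\cap\ell\subseteq\{0\}.$$
In particular, $N''$ is projective over $R$.

The module $kH=\mathrm{Ind}_R^{H\times R}k$ has variety $\ell$. Its tensor product with any module is filtered by copies of $kH$, so $\mathrm{thick}(kH)$ is a tensor ideal. Thick tensor ideals are determined by their supports [BCR]. Hence $N'\in\mathrm{thick}(kH)$.

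Define $F(U)=U\otimes_{kH}M$, with the diagonal action of $R$. This functor from $k[H\times R]$-modules to $\Lambda$-modules is exact and preserves projectives. Since $F(kH)=M$, we get
$$F(N')\in\mathrm{thick}(M).$$
On the other hand,
$$\mathrm{Hom}_B(M,F(N''))=N''\otimes_{kH}A=N''\oplus(N''\otimes_{kH}Y).$$
Both summands are projective over $R$, the second by Lemma 2.2. By (2), $F(N'')$ lies in the subcategory $M^\perp$ of objects receiving no nonzero stable map from any shift of $M$.

On $F(N)=Bf\otimes_{kH}fB$, the element $r$ acts by $x\otimes y\mapsto zx\otimes yz^{-1}$. So multiplication $F(N)\to B^\natural$ is a $\Lambda$-map. The element $\sum_{g\in[G/H]}gf\otimes fg^{-1}$ commutes with $B$, hence is fixed by $R$, and it maps to the unit $\mathrm{Tr}_H^G(f)$. Therefore $B^\natural$ is a summand of $F(N')\oplus F(N'')$.

By Krull–Schmidt, each indecomposable projective $B$-module, with trivial $R$-action, lies in $\mathrm{thick}(M)$ or in $M^\perp$. By (2), there is no nonzero $B$-homomorphism from a projective of the first kind to one of the second kind. Since $B$ is indecomposable with symmetric Cartan matrix, they are all of the same kind. They cannot all lie in $M^\perp$, since $M\cong T^\natural$ is a nonzero object of $\mathrm{thick}(B^\natural)$. Thus $B^\natural\in\mathrm{thick}(T^\natural)$.

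Finally, $-\otimes_\Sigma\mathbf t$ is an exact functor from the stable category of $\Lambda$ to $D(B)$, and it sends $X^\natural$ to $\bigoplus_nX[n]$. Hence $B$ lies in the localising subcategory generated by $T$. So $T$ is a compact generator of $D(B)$.

### Step 4. The Hochschild cohomology of $\Gamma$ lies in internal degree zero

An $A'$–$C$-bimodule $L$ that is finitely generated and projective over $C$ induces a transfer $t_L:HH_*(A')\to HH_*(C)$. Transfers are additive on short exact sequences and compatible with tensor products. They agree with the usual maps for bimodules given by algebra homomorphisms [Ke1, §2].

Regard $A$ as an $A^u$–$C$-bimodule, and put $I=\delta^{p-1}A$. It has the bimodule filtration
$$0\subseteq I\subseteq\ker\delta\subseteq\ker\delta^2\subseteq\dots\subseteq\ker\delta^p=A .$$
The factor $\ker\delta/I$ is $C$, with $A^u$ acting through $\mathrm{Br}_Z$. For $1\le j<p$, the map $\delta^j$ identifies $\ker\delta^{j+1}/\ker\delta^j$ with $I$. The right $C$-module $I$ is projective by Lemma 2.2. Therefore
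$$t_A=(\mathrm{Br}_Z)_*+p\,t_I=(\mathrm{Br}_Z)_* . \tag{6}$$

For $s\in k^\times$, let $\lambda_s\in A^\times$ act as $s^j$ on $M_j$. Conjugation by $\lambda_s$ induces automorphisms $\tilde\sigma_s$ of $A^u$ and $\sigma_s$ of $C$. Left multiplication by $\lambda_s$ identifies the bimodule $A$ with its twist by $\tilde\sigma_s$. So (6) gives
$$(\sigma_s)_*(\mathrm{Br}_Z)_*=(\mathrm{Br}_Z)_*(\tilde\sigma_s)_*=(\mathrm{Br}_Z)_* .$$
The map $(\mathrm{Br}_Z)_*$ is surjective, because $C\subseteq A^u$ is an algebra section of $\mathrm{Br}_Z$. Hence every $\sigma_s$ acts trivially on $HH_*(C)$. This says that $HH_*(\Gamma)$ lies in internal degree zero.

The duality used in Step 2 gives $\Gamma\cong\Gamma^*$ as graded bimodules. So $HH^n(\Gamma)\cong HH_n(\Gamma)^*$ also lies in internal degree zero.

Lemma 3.4 now gives $\dim Z(B)=\dim Z(C)$. By Lemma 2.1(b), **$\beta$ is bijective.**

### Step 5. Lifting to characteristic zero

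Let $\hat B$ be the block of $WG$ lifting $B$, and lift the terms of $T$ to projective $\hat B$-modules. Suppose that the differential $\partial$ has been lifted modulo $p^m$, giving a complex $T_m$.

The endomorphism complex of $T_m$ is free over $W/p^m$, and its reduction modulo $p$ has only even cohomology. It is therefore the sum of a contractible complex and a complex in even degrees. In particular, every class in $\Gamma$ lifts to a cycle $y$ of this endomorphism complex.

Choose lifts $\tilde\partial$ and $\tilde y$ modulo $p^{m+1}$. Write $\tilde\partial^2=p^mo$ and $[\tilde\partial,\tilde y]=p^mv$, using graded commutators. The identity
$$[\tilde\partial^2,\tilde y]=[\tilde\partial,[\tilde\partial,\tilde y]]$$
gives $[o,y]=[\partial,v]$ over $k$. So the obstruction class of $o$ in $\Gamma^2$ is central in $\Gamma$. It vanishes by Step 4, and we can correct $\tilde\partial$ to have square zero.

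In the limit we obtain a perfect complex $\hat T$ over $\hat B$ lifting $T$. By evenness again, $\hat\Gamma=\bigoplus_n\mathrm{Hom}(\hat T,\hat T[n])$ is $W$-free and $\hat\Gamma/p\hat\Gamma=\Gamma$. By Step 4 and Nakayama's lemma, $HH^*(\hat\Gamma)$ lies in internal degree zero.

We claim that $\hat T$ generates $D(\hat B)$. Suppose that $V\ne0$ and $R\mathrm{Hom}(\hat T,V)=0$. Step 3 gives $V\otimes^L_Wk=0$, so $V$ is isomorphic to a complex over the semisimple algebra $\hat B[1/p]$. Some nonzero central idempotent $\epsilon$ of that algebra then annihilates the cohomology of $\hat T[1/p]$. Choose $j$ with $p^j\epsilon\in\hat B\setminus p\hat B$. This central element maps to zero in the torsion-free algebra $\hat\Gamma$. Its reduction is a nonzero element of $\ker\beta$, contradicting Step 4.

### Step 6. The complex $T$ is tilting

By Lemma 3.4, $HH^1(\hat\Gamma)\cong HH^1(\hat B)$. The latter is a summand of
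$$HH^1(WG)=\bigoplus_g\mathrm{Hom}(C_G(g),W)=0,$$
where $g$ runs over conjugacy class representatives.

Suppose that $\Gamma\ne\Gamma^0$, and let $m>0$ be the greatest common divisor of its degrees. The derivation multiplying $\hat\Gamma^n$ by $n/m$ is inner, and so is its reduction modulo $p$. By (5), the scalars in Lemma 3.3 are all equal. Hence $p$ divides $n/m$ whenever $\Gamma^n\ne0$, contradicting the choice of $m$.

Thus $T$ is a tilting complex with endomorphism algebra $C$. ∎

## 5. Proof of Theorem A

Derived equivalent algebras have isomorphic centres, so the condition $\mathrm k(B)=\mathrm k(B_Z)$ is necessary.

Conversely, assume this condition. Choose a chain $1=Z_0<\dots<Z_n=Z$ with $Z_{j+1}=Z_j\langle u_j\rangle$ and $u_j^p\in Z_j$. By Lemma 2.1, the maps $Z(B_{Z_j})\to Z(B_{Z_{j+1}})$ are surjective, so they are all bijective. The preimage $z$ of $u_je_{Z_{j+1}}$ then satisfies $z^p=u_j^pe_{Z_j}$. Theorem 2.3, applied in $C_G(Z_j)$, shows that $B_{Z_j}$ and $B_{Z_{j+1}}$ are derived equivalent. This proves the first assertion.

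For (a) and (b) we use the Higman ideal $\mathrm{Hig}(B)=\mathrm{Tr}_1^G(B)$. It consists of the elements of $Z(B)$ killed by $\mathrm{Br}_Q$ for every $p$-subgroup $Q\ne1$. These elements are supported on $p$-regular classes. By a theorem of Brauer, $\dim\mathrm{Hig}(B)$ is the rank of the Cartan matrix modulo $p$.

Call a block *good* if its fusion system has trivial centre or its Higman ideal is zero.

**Lemma 5.1.** *Let $1\ne Z\le Z(\mathcal F)$. Suppose that, for every fully centralised subgroup $1\neq Q\le P$, the block of $C_G(Q)/Z(Q)$ dominated by $B_Q$ is good. Then $\ker\beta=\mathrm{Hig}(B)$.*

*Proof.* The inclusion $\mathrm{Hig}(B)\subseteq\ker\beta$ is clear. Let $0\ne y\in\ker\beta$, and choose $Q$ of maximal order with $\mathrm{Br}_Q(y)\ne0$. We must show that $Q=1$.

After conjugating, we may assume that $Q\le P$ is fully centralised and $\mathrm{Br}_Q(y)e_Q\ne0$. We have $Z\not\le Q$, since otherwise $\mathrm{Br}_Q(y)e_Q=\mathrm{Br}_Q(\beta(y))e_Q=0$.

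Put $L=C_G(Q)$. Let $J$ be the ideal of $Z(kL)$ spanned by the class sums with defect group $Z(Q)$. By maximality, $Q$ is a Sylow subgroup of $C_G(g)$ for every $g$ in the support of $\mathrm{Br}_Q(y)$. Hence $\mathrm{Br}_Q(y)\in J$, and so $Je_Q\neq0$.

The $kZ(Q)$-module $J$ is free on its $p$-regular class sums. These map bijectively to the defect-zero class sums of $L/Z(Q)$. Thus $Je_Q\otimes_{kZ(Q)}k$ is the Higman ideal of the dominated block, and it is nonzero by Nakayama's lemma.

The fusion system of that block is $C_{\mathcal F}(Q)/Z(Q)$, whose centre contains the nontrivial image of $Z$. So the block is not good, which forces $Q=1$. ∎

**Case (a).** By Lemmas 2.1 and 5.1, it suffices to show that every block is good when $p$ is odd. We use induction on $|G|$. Let $u\in Z(\mathcal F)$ have order $p$, and take $Z=\langle u\rangle$. By induction and Lemma 5.1, $\ker\beta=\mathrm{Hig}(B)$.

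Choose an integer $m$ with $m\equiv-1\pmod{|G|_p}$ and $m\equiv1\pmod{|G|_{p'}}$. Class multiplication constants are Galois invariant. Hence $g\mapsto g^m$ induces algebra automorphisms $\psi$ of $Z(kG)$ and $Z(kH)$, which commute with $\mathrm{Br}_Z$. They fix all elements supported on $p$-regular classes, including the block idempotents.

Choose $y\in Z(B)$ with $\beta(y)=u^{(p+1)/2}e$. It is a unit, and we put $z=y\,\psi(y)^{-1}$. Then
$$\beta(z)=ue,\qquad\psi(z)=z^{-1}.$$
Now $z^p-b\in\ker\beta=\mathrm{Hig}(B)$, so $\psi$ fixes $z^p$. This gives $z^{2p}=b$. As $z$ is unipotent and $p$ is odd, $z^p=b$. Theorem 2.3 yields $\mathrm{Hig}(B)=\ker\beta=0$.

**Case (b).** The blocks occurring in Lemma 5.1 inherit the property of having an abelian hyperfocal subgroup. So it suffices to prove that $B$ is good whenever $D$ is abelian.

The saturated subsystem $O^p(\mathcal F)$ on $D$ has hyperfocal subgroup $D$ [AKO, I.7]. Since $D$ is abelian, this says that $D=[D,E_0]$ for a $p'$-group $E_0\le\mathrm{Aut}_{\mathcal F}(D)$. Hence $C_D(E_0)=1$, and $D\cap Z(\mathcal F)=1$.

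Let $S=iBi$ be a source algebra associated with $(P,e_P)$. By Puig's theorem [Pu2, Theorem 1.8], there is a $P$-stable unitary subalgebra $S_1\supseteq Di$ with
$$S=\bigoplus_{v\in[P/D]}S_1v .$$
It is unique up to $(S^P)^\times$-conjugacy, and is called the *hyperfocal subalgebra*. Thus $S$ is a crossed product graded by $P/D$.

Let $1\ne u\in Z(\mathcal F)$, take $Z=\langle u\rangle$, and choose $y\in Z(B)$ with $\beta(y)=ue$. Since $uD$ is central in $P/D$, the component $z$ of $yi$ in degree $uD$ is central in $S$. The Brauer map at $\langle u\rangle$ respects the grading, so $z$ has Brauer image $u\,\mathrm{Br}_Z(i)$. Hence $z$ is a central unit of nontrivial degree.

Primitive idempotents $\epsilon,\epsilon'$ of $S_1$ remain primitive in $S$, by Green's indecomposability theorem for crossed products. Multiplication by $z$ permutes the homogeneous components of $\epsilon S\epsilon'$ in orbits of length divisible by $p$. So every Cartan invariant is divisible by $p$, and $\mathrm{Hig}(B)=0$.

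**Case (c).** The number of weights of $B$ is a sum over the $\mathcal F$-classes of centric subgroups $Q$. The term for $Q$ counts the defect-zero characters of $N_G(Q,e_Q)/Q$ lying over $e_Q$. Each such $Q$ contains $Z$, and $N_G(Q,e_Q)\le C_G(Z)$. Thus $B$ and $B_Z$ have equally many weights, and $\mathrm l(B)=\mathrm l(B_Z)$.

The same argument gives $\mathrm l(B_{\langle v\rangle})=\mathrm l(B_{\langle v\rangle Z})$ for every fully centralised $v\in P$. Summing over the $\mathcal F$-classes of elements, Brauer's formula gives $\mathrm k(B)=\mathrm k(B_Z)$. ∎

## 6. Proof of Theorem B

Let $S$ and $S'$ be crossed products graded by a finite group $U$. Write $S\rightsquigarrow S'$ if there is a tilting complex $X$ over $S_1$ such that $X\otimes_{S_1}S_v\cong X$ for all $v\in U$, and
$$S'\cong\mathrm{End}(X\otimes_{S_1}S)=\bigoplus_{v\in U}\mathrm{Hom}(X,X\otimes_{S_1}S_v)$$
as graded algebras. Then $X\otimes_{S_1}S$ is tilting. So $S$ is derived equivalent to $S'$, and $S_1$ to $S'_1$.

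For a surjection $\pi:U'\to U$, put
$$\pi^*S=\bigoplus_{v\in U'}S_{\pi(v)}\otimes v\ \subseteq\ S\otimes kU'.$$
If $S\rightsquigarrow S'$, then the same complex $X$ shows that $\pi^*S\rightsquigarrow\pi^*S'$.

Now let $S=iBi$ be a source algebra, with its grading by $P/D$.

**Lemma 6.1.** *Suppose that $D$ is abelian and $u\in Z(\mathcal F)$ has order $p$. The Brauer quotient $S(u)$ at $\langle u\rangle$ is a source algebra of $B_{\langle u\rangle}$, with hyperfocal subalgebra $S_1(u)$, and $S\rightsquigarrow S(u)$.*

*Proof.* Use the notation of Section 4. As in Lemma 2.1, we may choose $i$ with $i=if=fi$. The map $\mathrm{Br}_Z:(kG)^P\to(kH)^P$ is surjective, so $\mathrm{Br}_Z(i)$ is a source idempotent of $C$. The grading passes to $S(u)$, and Puig's characterisation identifies $S_1(u)$ as its hyperfocal subalgebra.

By Theorem A, $\beta$ is bijective. The argument in Case (b) then shows that $zi$ is homogeneous of degree $uD$, where $z=\beta^{-1}(ue)$. Let $r$ act on $S$ as left multiplication by $uz^{-1}i\in S_1$. Then $S$ is the $S\otimes kR$-module induced from the $S_1\otimes kR$-module $S_1$. Its stable endomorphism algebra is the graded algebra $S(u)$.

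The module $iB$ is the summand of $M$ corresponding to the full idempotent $\mathrm{Br}_Z(i)$ of $C$. Passing through the Morita equivalence between $B$ and $S$, Section 4 gives a stable isomorphism $S\cong T'^\natural$, where $T'$ is a tilting complex over $S$.

Let $T_1$ be the restriction of $T'$ to $S_1$. It generates, because $T'$ does. The complex $T_1\otimes_{S_1}S\cong T'\otimes k[P/D]$ is filtered by copies of $T'$, since $P/D$ is a $p$-group. By adjunction, $T_1$ is tilting. The algebra $S_1$ is self-injective, as $S$ is self-injective and free over $S_1$ on both sides. So by (1), the functor $\natural$ is fully faithful on $\mathrm{add}\,T_1$, even without weights.

The summand $S_1$ of $T_1^\natural\cong S$ is therefore $X^\natural$ for a summand $X$ of $T_1$. Left multiplication by $v\in P$ is an isomorphism $S_1\cong vS_1$ of $S_1\otimes kR$-modules. Each $X\otimes_{S_1}vS_1$ lies in $\mathrm{add}\,T_1$, so full faithfulness gives
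$$X\otimes_{S_1}vS_1\cong X,\qquad T_1\cong X^{\oplus|P:D|}.$$
Thus $X$ is an invariant tilting complex. Inducing the isomorphism $X^\natural\cong S_1$ and applying (1) gives $\mathrm{End}(X\otimes_{S_1}S)\cong S(u)$ as graded algebras. ∎

*Proof of Theorem B.* Assume $D\le Z(P)$. If $Q\le P$ is centric and fully normalised, then $D\le Q$, and $O^{p'}(\mathrm{Aut}_{\mathcal F}(Q))$ centralises $D$. Its $p'$-elements also centralise $Q/D$, so they are trivial. Hence $\mathcal F$ has no essential subgroups. It is therefore the fusion system of $P\rtimes E$, where $E$ is the inertial quotient. By coprime action, $P=D\times C_P(E)$.

We show by induction on $|P:D|$ that there is a chain
$$S\rightsquigarrow\cdots\rightsquigarrow\bar S\otimes k[P/D],$$
where $\bar S$ is a source algebra of a block $\bar B$ of a section of $G$, with defect group $D$. If $P=D$, take $\bar B=B$.

Otherwise choose $u\in Z(C_P(E))$ of order $p$. Then $u\in Z(\mathcal F)$ and $u\notin D$. The quotient $S'=S(u)/(u-1)$ is graded by $P/D\langle u\rangle$ and has identity component $S_1(u)$. Sending a homogeneous element $s$ to $\bar s\otimes\deg s$ gives
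$$S(u)\cong\pi^*S',\qquad \pi:P/D\to P/D\langle u\rangle .$$

The algebra $S'$ is a source algebra of the block of $C_G(u)/\langle u\rangle$ dominated by $B_{\langle u\rangle}$. Indeed, its Brauer quotient at $P/\langle u\rangle$ is nonzero. It is primitive by Green's indecomposability theorem, since the $kP$–$S'$-bimodule $S'$ is induced from $S'_1$ and $(S'_1)^P$ is local.

This block has fusion system $\mathcal F/\langle u\rangle$, central hyperfocal subgroup isomorphic to $D$, and hyperfocal subalgebra $S_1'$. Apply the induction hypothesis to $S'$, pull the chain back along $\pi$, and precede it by Lemma 6.1. This proves assertions 1 and 2.

For assertion 3, recall that the Külshammer–Puig class $\alpha\in H^2(E,k^\times)$ is determined by the central extension
$$N_{S^\times}(P)\big/P(1+J(S^P))$$
of $E$ by $k^\times$. Recall also that a block with normal defect group $P$ is Morita equivalent to $k_\alpha(P\rtimes E)$ [Th, §§44–47]. Taking the Brauer quotient at $u$ and factoring out $u-1$ both induce isomorphisms of these central extensions. So $\bar B$ has the same $E$ and $\alpha$ as $B$.

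If $\bar B$ satisfies Broué's conjecture, then assertion 2 shows that $B$ is derived equivalent to
$$k_\alpha(D\rtimes E)\otimes k[P/D]\cong k_\alpha(P\rtimes E),$$
and hence to its Brauer correspondent in $N_G(P)$.

Finally, the Brauer correspondent of $B$ in $N_G(D)$ has the same $P$, $\mathcal F$ and $\alpha$. Applying the construction to it produces a block with normal defect group $D$. So it too is derived equivalent to $k_\alpha(P\rtimes E)$. ∎
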